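\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{dff}[prop]{Definition}
\newtheorem{REM}[prop]{Remark}
\newtheorem{EX}[prop]{Example}
\newenvironment{df}{\begin{dff}\rm}{\end{dff}}
\newenvironment{rem}{\begin{REM}\rm}{\end{REM}}
\newenvironment{example}{\begin{EX}\rm}{\end{EX}}
\newenvironment{pf}{\noindent{\bf Proof}:}{\hfill$\Box$\medskip}
\numberwithin{equation}{section}
\newcommand{\liek}{\mathfrak k}
\newcommand{\liet}{\mathfrak t}
\newcommand{\liez}{\mathfrak z}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cald}{\mathcal D}
\newcommand{\calk}{\mathcal K}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Hodge--Riemann relations for the normsquare of the moment map}
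\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

Suppose that a compact connected Lie group $K$ acts by holomorphic isometries
on a compact connected K\"ahler manifold $(X,\omega)$, with moment map
$\mu:X\to\liek^*$. The main example is a nonsingular projective variety with
a linear action of the complexification $G$ of $K$. Fix an invariant inner
product on $\liek$. The Morse stratification $\{S_\beta\}$ of $\|\mu\|^2$ is
equivariantly perfect, and so the restriction map
$\rho:H^*_K(X)\to H^*_K(X^{ss})$ to the semistable stratum is onto \cite{K2}.

If every semistable point is stable, then $H^*_K(X^{ss})$ is the cohomology of
the compact K\"ahler orbifold $X/\!/G$. It satisfies Poincar\'e duality and
the Hodge--Riemann relations, and $\ker\rho$ can be read off from intersection
numbers. Otherwise $H^*_K(X^{ss})$ is infinite dimensional and there is no
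fundamental class. One then usually passes to a finite dimensional substitute,
such as the cohomology of a partial desingularisation \cite{K4} or
intersection cohomology \cite{JKKW,Kiem}. Kirwan's refined stratification
\cite{R} keeps all of $X^{ss}$, but it is not perfect. The descriptions of
$\ker\rho$ in \cite{R} which rest on duality (Lemma 7.5 and Lemma 7.10(iii))
are proved there only when $G$, or in the second case its maximal torus, has no
strictly semistable points.

Here we show that duality and the Hodge--Riemann relations hold for the whole
of equivariant cohomology, with no hypothesis on the action. The part of the
fundamental class is taken by Witten's integral \cite{W}
\[
I_a(\alpha)=(2\pi)^{-\dim K/2}\int_{\liek}e^{-\|\xi\|^2/2}
\int_X\alpha(i\xi)\,e^{a\omega+ia\la\mu,\xi\ra}\,d\xi\qquad(a>0),
\]
in which $X$ is weighted by $e^{-a^2\|\mu\|^2/2}$. There are three results.

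First, for every $a>0$ and every $k$, the pairing $I_a(\alpha\bar\alpha')$ is
nondegenerate on the classes of degree at most $k$, and on the orthogonal
complement of the lower degrees it has the Hodge--Riemann signs (Theorem
\ref{HR}). So $H^*_K(X)$ carries natural Hodge norms $\|\cdot\|_a$. For trivial
$K$ this is the classical theorem.

Secondly, these norms recover the filtration given by the Morse stratification:
\[
\lim_{a\to\infty}-\frac{2}{a^2}\log\|\alpha\|_a^2
=\min\{\|\beta\|^2:\alpha|_{S_\beta}\neq0\},
\]
and the Hodge--Riemann relations hold separately at each critical value
(Theorem \ref{morse}).

Thirdly, however singular the quotient may be, $H^*_K(X^{ss})$ has a natural
trace for which duality and the Hodge--Riemann relations hold (Theorem
\ref{sing}). The two descriptions of $\ker\rho$ mentioned above then extend to
all quotients (Corollary \ref{kernel}). This applies to moduli of semistable
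bundles on a curve in every rank and degree.

Witten's integral has mainly been studied as a generating function. Jeffrey and
Kirwan \cite{JK} expressed it through intersection numbers on $X/\!/G$, Paradan
\cite{P} localised it on the critical set of $\|\mu\|^2$, and its singular case
is examined in \cite{JKKW}. I know of no earlier result on the signature of the
pairing that it defines. The closest positivity results are the log-concavity
of the Duistermaat--Heckman measure \cite{Gr,O}, which is a limiting case of
the degree zero part of Corollary \ref{concave}, and the finite dimensional
Hodge--Riemann relations for characteristic classes in \cite{LS,LZ}. The
perturbation of $\mu$ and the reduction to a maximal torus follow \cite{R},
\S\S6--7.

Two things are not achieved here. The first theorem is false for general
symplectic manifolds (Remark \ref{sympl}), and nothing below decides the
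question of Karshon and Tolman whether hard Lefschetz, or at least unimodality,
holds for Hamiltonian circle actions with isolated fixed points (see
\cite{Cho}). Also, only the exponential decay rates of the norms are
determined; the powers of $a$ are not matched with the refined strata of
\cite{R}.

After the background in \S1, the linear algebra is set out in \S2 and the
Hodge--Riemann relations are proved in \S3. In \S4 the asymptotics are found
for a torus and a generic moment map, and \S5 removes both restrictions.
Singular quotients are treated in \S6.

\section{Background}

Cohomology has complex coefficients and $n=\dim_\CC X$. We identify $\liek$
with its dual. The Cartan model is normalised so that a weight of a torus
represents its own Chern class, and $\mu$ is scaled so that
$\varpi=\omega+\la\mu,\cdot\ra$ is equivariantly closed. Let $T$ be a maximal
torus with Weyl group $W$, and let $\cald\in H^{2\nu}(BT)$ be the product of
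the $\nu$ positive roots. For any $K$-space $U$, multiplication by $\cald$
identifies $H^*_K(U)=H^*_T(U)^W$ with the anti-invariants in $H^*_T(U)$.

We split the strata into connected components, write $d_\beta$ for the real
codimension of $S_\beta$, and put $X_r=\{\|\mu\|^2<r\}$. The following facts
come from \cite{AB} and \cite{K2}, \S\S4--5.

\begin{prop}\label{back}
i) $H^*_T(X)$ is a free $H^*(BT)$-module which maps onto $H^*(X)$ and injects
into $H^*_T(X^T)$.

\noindent ii) $X_r$ has the same equivariant cohomology as the union of the
strata with $\|\beta\|^2<r$. The kernels $\calk_r$ of the restrictions
$H^*_K(X)\to H^*_K(X_r)$ form a finite decreasing filtration, whose graded
piece at $r$ is $\bigoplus_{\|\beta\|^2=r}H_K^{*-d_\beta}(S_\beta)$.

\noindent iii) Let $Z$ be a component of the fixed set of $\beta\in\liet$. Let
$N^-$ be its negative normal bundle for the function $\la\mu,\beta\ra$, and let
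$b$ be the value of this function on $Z$. For each homogeneous
$\eta\in H^*_T(Z)$ there is a homogeneous $\alpha\in H^*_T(X)$ with
$\alpha|_Z=e(N^-)\eta$ which vanishes on $\{\la\mu,\beta\ra<b\}$ and on the
other fixed components with value $b$. The Euler class $e(N^-)$ is not a
zero-divisor on any nonempty invariant submanifold of $Z$.
\end{prop}

Define the \emph{level} of a nonzero class $\alpha$ by
\[
c(\alpha)=\sup\{r:\alpha\in\calk_r\}=\min\{\|\beta\|^2:\alpha|_{S_\beta}\ne0\},
\]
and put $c(0)=\infty$. Thus $\ker\rho=\{\alpha:c(\alpha)>0\}$, and the level of
a product is at least the level of either factor. Write $c_T$ for the level
defined by the moment map $\mu_T$ of $T$. The next lemma is proved by Martin's
argument \cite{M}; compare \cite{ES} and \cite{R}, Lemma 7.10.

\begin{lem}\label{level}
If $\alpha\in H^*_K(X)$ then $c(\alpha)=c_T(\cald\alpha)$.
\end{lem}

\begin{pf}
The set $U=\{\|\mu_T\|^2<r\}$ contains $X_r$. If $\cald\alpha$ vanishes on $U$
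then it vanishes on $X_r$, and hence so does $\alpha$. Conversely let
$\mu_\perp$ be the component of $\mu$ in $\liet^\perp$. Up to sign $\cald$ is
the pullback by $\mu_\perp$ of the Thom class of $\liet^\perp$, so it vanishes
where $\mu_\perp\ne0$. The open sets $X_r$ and $U\cap\{\mu_\perp\neq0\}$ cover
$U$. Hence if $\alpha$ vanishes on $X_r$ then $\cald\alpha$ vanishes on $U$.
\end{pf}

Writing $T$ as a product of circles, we can approximate the homotopy quotient
of $X$ by holomorphic $X$-bundles over products of projective spaces. These are
compact K\"ahler manifolds, so $H^*_T(X)$ has a Hodge decomposition. It is the
one induced from $H^*(X^T)\otimes H^*(BT)$, in which linear forms on $\liet$
have type $(1,1)$. It is therefore compatible with $W$ and with surjections of
tori, and it gives a bigrading of $H^*_K(X)$. The class $\varpi$ has type
$(1,1)$.

Let $\EE$ denote the mean over a standard Gaussian vector $\xi\in\liek$, so that
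\[
I_a(\alpha)=\EE\int_X\alpha(i\xi)\,e^{a\omega+ia\la\mu,\xi\ra}.
\]
This is analytic in $a$, with derivative $I_a(\varpi\alpha)$. It is real on
real classes, by the symmetry $\xi\mapsto-\xi$, and by the abelian localisation
formula \cite{AB,BV} it vanishes in bidegree $(p,q)$ if $p\ne q$. Witten's
parameter $\epsilon$ corresponds to $a^{-2}$. The Weyl integration formula gives
\begin{equation}\label{weyl}
I_a(\alpha)=\kappa_K(-1)^\nu I^T_a(\cald^2\alpha)
\end{equation}
with a constant $\kappa_K>0$, where $I^T_a$ is the integral for $T$.

\begin{lem}\label{decay}
If $r<c(\alpha)$ then $I_a(\alpha)=O(e^{-ra^2/2})$ as $a\to\infty$.
\end{lem}

\begin{pf}
Choose $r'$ with $r<r'<c(\alpha)$. Using a cutoff function we can represent
$\alpha$ by a form supported in $\{\|\mu\|^2\ge r'\}$. For any polynomial $f$,
the mean $\EE[f(i\xi)e^{ia\la\mu,\xi\ra}]$ is $e^{-a^2\|\mu\|^2/2}$ times a
polynomial in $a\mu$.
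\end{pf}

We call a function of $a$ \emph{exponentially small} if it is $O(e^{-sa^2})$
for some $s>0$, and \emph{subexponential} if it is $O(e^{sa^2})$ for every
$s>0$. We need the following case of the theorem of Witten and Jeffrey--Kirwan
\cite{W,JK}.

\begin{prop}\label{regular}
Let $K$ be a torus, let $0$ be a regular value of $\mu$, and let
$Y=\mu^{-1}(0)/K$ be nonempty. There are $\kappa>0$ and $\Theta\in H^4(Y)$ such
that $I_a(\alpha)-\kappa\int_Y\rho(\alpha)e^{a\omega+\Theta}$ is exponentially
small for every $\alpha$. In particular, if $\alpha$ has degree $l$ and
$m=\dim_\CC Y$, then
\[
I_a(\alpha)=\kappa\,a^{m-l/2}\Big(\int_Y\rho(\alpha)e^\omega+o(1)\Big).
\]
\end{prop}

\section{Polarisations of graded algebras}

Let $A=\bigoplus_{p,q\geq0}A^{p,q}$ be a graded-commutative algebra with finite
dimensional pieces and a conjugation exchanging $A^{p,q}$ and $A^{q,p}$. By a
\emph{trace} we mean a real linear functional $\lambda$ on $A$ which vanishes
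on $A^{p,q}$ for $p\ne q$. It need not be concentrated in one degree. Put
\[
F^{p,q}=\bigoplus_{j\ge0}A^{p-j,q-j},\qquad F_k=\bigoplus_{p+q=k}F^{p,q}.
\]
Thus $F_k$ is the sum of the parts of degrees $k,k-2,\dots$, and its summands
$F^{p,q}$ are orthogonal for the form $\lambda(\alpha\bar\alpha')$. Let
$G^{p,q}$ be the orthogonal complement of $F^{p-1,q-1}$ in $F^{p,q}$.

\begin{df}
The trace $\lambda$ is a \emph{polarisation} if for all $p,q$, with $k=p+q$,
the form $\lambda(\alpha\bar\alpha')$ is nondegenerate on $F^{p,q}$ and
\[
i^{p-q}(-1)^{k(k-1)/2}\lambda(\alpha\bar\alpha)>0
\quad\mbox{for }0\ne\alpha\in G^{p,q}.
\]
In this case $A=\bigoplus G^{p,q}$, and the \emph{Hodge norm} of a class with
components $\alpha^{p,q}\in G^{p,q}$ is given by
$\|\alpha\|^2=\sum|\lambda(\alpha^{p,q}\overline{\alpha^{p,q}})|$.
\end{df}

On the diagonal $p-q=d$ the form
$h(\alpha,\alpha')=i^{d^2}\lambda(\alpha\bar\alpha')$ is Hermitian, and the
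inequality says that $h$ has sign $(-1)^q$ on $G^{p,q}$. Given nondegeneracy,
this is equivalent to
\begin{equation}\label{sign}
{\rm sign}\,(h|F^{p,q})-{\rm sign}\,(h|F^{p-1,q-1})=(-1)^q\dim A^{p,q}.
\end{equation}
We write $\delta^{p,q}(\lambda)$ and $\delta_k(\lambda)$ for the absolute
values of the Gram determinants on $F^{p,q}$ and $F_k$ in fixed bases.

Let $S$ be the algebra of polynomials on a Euclidean space, with linear forms
of type $(1,1)$. It has the \emph{Gaussian trace} $g(f)=\EE f(i\xi)$.

\begin{lem}\label{basic}
i) If $(Y,\omega)$ is a compact K\"ahler orbifold, then
$\alpha\mapsto\int_Y\alpha e^\omega$ is a polarisation of $H^*(Y)$.

\noindent ii) If $\lambda$ is a polarisation of $A$, then $\lambda\otimes g$ is
a polarisation of $A\otimes S$. For any trace $\lambda$, up to a positive
constant,
\[
\delta^{p,q}(\lambda\otimes g)=\prod_{j\ge0}\delta^{p-j,q-j}(\lambda)^{\dim S^{j,j}}.
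\]
\end{lem}

\begin{pf}
i) By the hard Lefschetz theorem and the Hodge--Riemann relations \cite{B,WZ},
$H^*(Y)$ is an orthogonal sum of strings $\pi,\omega\pi,\dots,\omega^l\pi$.
Here $\pi$ is primitive of some type $(p,q)$, and $h(\pi,\pi)$ has sign
$(-1)^q$. The Gram matrix of a string is $l!\,h(\pi,\pi)$ times
$(1/(l-r-s)!)_{r,s}$. Multiplying row $r$ by $(l-r)!$ turns the entries of
column $s$ into the values at $l-r$ of a monic polynomial of degree $s$. So
Vandermonde's formula gives, for $j\le l$,
\[
\det\Big(\frac1{(l-r-s)!}\Big)_{0\le r,s\le j}
=(-1)^{j(j+1)/2}\prod_{r=0}^j\frac{r!}{(l-r)!}.
\]
Hence the $j$th vector of the orthogonalised string has sign $(-1)^{q+j}$.

ii) Let ${\rm He}_J$ be the monic Hermite polynomials in orthonormal
coordinates. The real polynomials $f_J(t)=i^{|J|}{\rm He}_J(-it)$ are
orthogonal for $g$, and $g(f_J^2)=(-1)^{|J|}J!$. Both claims follow from the
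orthogonal decomposition
$F^{p,q}(A\otimes S)=\bigoplus_JF^{p-|J|,q-|J|}(A)f_J$.
\end{pf}

In the case of Lemma \ref{basic}(i), polarisations are the nilpotent orbits of
\cite{CKS}. The next lemma is the corresponding form of Griffiths' curvature
computation for Hodge bundles \cite{G}.

\begin{lem}\label{curv}
Let $\theta\in A^{1,1}$ be real. Let $\lambda_s$, for $s$ in an interval, be
polarisations with $\frac{d}{ds}\lambda_s(\alpha)=\lambda_s(\theta\alpha)$.
Then $\log\delta^{p,q}(\lambda_s)$ is concave in $s$.
\end{lem}

\begin{pf}
Fix $s$ and choose an orthogonal basis $e_r$ of $F^{p,q}$, made of bases of the
spaces $G^{p-j,q-j}$, with $h(e_r,e_r)=\varepsilon_r=\pm1$. The first two
derivatives of the Gram matrix are $h(\theta e_r,e_{r'})$ and
$h(\theta e_r,\theta e_{r'})$. Let $P$ be the orthogonal projection onto
$F^{p,q}$ and put $w_r=\theta e_r-P\theta e_r$. Then
\[
\frac{d^2}{ds^2}\log\delta^{p,q}
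=\sum_r\varepsilon_rh(\theta e_r,\theta e_r)
-\sum_{r,r'}\varepsilon_r\varepsilon_{r'}|h(\theta e_r,e_{r'})|^2
=\sum_r\varepsilon_rh(w_r,w_r).
\]
If $e_r\in F^{p-1,q-1}$ then $w_r=0$. Otherwise $e_r\in G^{p,q}$ and
$w_r\in G^{p+1,q+1}$, and $h$ has opposite signs on these two spaces.
\end{pf}

\section{The Hodge--Riemann relations in equivariant cohomology}

\begin{thm}\label{HR}
For every $a>0$, Witten's integral $I_a$ is a polarisation of $H^*_K(X)$.
\end{thm}

We shall obtain $I_a$ as a limit of integrals over compact K\"ahler manifolds.
A limit of nondegenerate forms can of course be degenerate, and it is Lemma
\ref{curv} which prevents this.

\medskip
\begin{pf}
\emph{Step 1: reduction to a torus.} The trace $I_a^T$ is $W$-invariant. If it
is a polarisation, the spaces $G^{p,q}$ are $W$-stable and the form is
nondegenerate, with the same signs, on their anti-invariant parts.
Multiplication by $\cald$ identifies $F^{p,q}$ for $K$ with the anti-invariant
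part of $F^{p+\nu,q+\nu}$ for $T$. The shift of $q$ by $\nu$ is compensated by
the sign in (\ref{weyl}). So we may assume that $K=T$.

\smallskip
\emph{Step 2: small $a$.} If $\eta$ has degree $l$ and $f\in S=H^*(BT)$, then
\[
I_a(\eta f)=a^{n-l/2}\,\EE\Big[f(i\xi)\int_X\eta(ia\xi)\,
e^{\omega+ia\la\mu,\xi\ra}\Big].
\]
Choose bihomogeneous classes $\eta_r\in H^*_T(X)$ which restrict to a basis of
$H^*(X)$. By Proposition \ref{back}(i), the classes $a^{\deg\eta_r/2}\eta_rf$,
with $f$ a monomial, form a basis of $H^*_T(X)$. As $a\to0$ the Gram matrix of
$a^{-n}I_a$ in this basis tends to that of the trace
$(\int_X\cdot\,e^\omega)\otimes g$ on $H^*(X)\otimes S$, which is a
polarisation by Lemma \ref{basic}. Thus for each $(p,q)$, nondegeneracy and
(\ref{sign}) hold for small $a$. It remains to prove that
$\delta^{p,q}(I_a)\neq0$ for all $a>0$, since the signatures are then constant.

\smallskip
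\emph{Step 3: finite dimensional approximation.} The convex cone generated by
the tensors $v\otimes v$, for cocharacters $v$ of $T$, is dense in the cone of
positive semidefinite tensors, and so contains its interior. Using each $v$
together with $-v$, we can therefore choose cocharacters $v_1,\dots,v_m$ and
numbers $\sigma_j>0$ with
\[
\sum_j\sigma_j^2\,v_j\otimes v_j={\rm id},\qquad\sum_j\sigma_jv_j=0.
\]
Let $T'=(S^1)^m$ act on $X$ through the surjection whose derivative is
$\phi(x)=\sum x_jv_j$. If $\zeta_1,\dots,\zeta_m$ are independent standard
Gaussians and $u_j=\sigma_j\zeta_j$, then $\phi(u)$ is a standard Gaussian
vector in $\liet$. Let $S'$ be the algebra generated by those linear forms in
$x$ whose values at $u$ are uncorrelated with $\phi(u)$, and hence independent
of it. It has the Gaussian trace $g'(f)=\EE f(iu)$, and
$H^*_{T'}(X)=H^*_T(X)\otimes S'$.

Let $E_N=X\times_{T'}(S^{2N-1})^m$. This is a holomorphic $X$-bundle over
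$(\PP^{N-1})^m$, and $x_j$ is the $j$th hyperplane class. Put
\[
x_j^0=\sigma_j\sqrt N,\qquad b_j=\sqrt N/\sigma_j,\qquad
\Omega_a=a\varpi+\sum_j b_jx_j .
\]
If $b_j>a\max|\la\mu,v_j\ra|$ for all $j$, then $E_N$ is a K\"ahler quotient of
$(X,a\omega)\times(\CC^N)^m$ with K\"ahler class $\Omega_a$. Given $a_1>0$,
this holds for all $a\in(0,a_1]$ once $N$ is large.

The integral $\int_{E_N}\eta\,e^{\Omega_a}$ is the coefficient of
$(x_1\cdots x_m)^{N-1}$ in
\[
e^{\sum b_jx_j}\int_X\eta(x)\,e^{a\omega+a\la\mu,\phi(x)\ra}.
\]
For $b>0$, $x^0>0$ and $l\le N-2$, the coefficient of $x^{N-1}$ in $x^le^{bx}$
is
\[
\frac1{2\pi}\int_{-\infty}^\infty(x^0+iu)^{l-N}e^{b(x^0+iu)}\,du .
\]
We apply this in each variable, with $b=b_j+a\la\mu,v_j\ra$, to the class
$\eta=\alpha\cdot f(x-x^0)$, where $\alpha\in H^*_T(X)$ and $f\in S'$. Since
$\phi(x^0)=0$, we find that $\int_{E_N}\eta\,e^{\Omega_a}$ is a positive
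constant, depending only on $N$, times
\[
\int_{{\mathbb R}^m}f(iu)\Big(\int_X\alpha(i\phi(u))\,
e^{a\omega+ia\la\mu,\phi(u)\ra}\Big)
\prod_j\frac{e^{i\sqrt N\zeta_j}}{(1+i\zeta_j/\sqrt N)^N}\,d\zeta .
\]
The first two factors have polynomial growth. The $j$th factor of the product
tends to $e^{-\zeta_j^2/2}$, and its modulus $(1+\zeta_j^2/N)^{-N/2}$ decreases
with $N$. By dominated convergence the integral tends to
$(2\pi)^{m/2}I_a(\alpha)g'(f)$.

\smallskip
\emph{Step 4: nondegeneracy.} Fix $(p,q)$. For large $N$ the map
$\alpha\otimes f\mapsto\alpha\cdot f(x-x^0)$ identifies
$F^{p,q}(H^*_T(X)\otimes S')$ with $F^{p,q}(H^*(E_N))$, and it does not depend
on $a$. By Lemmas \ref{basic}(i) and \ref{curv}, the absolute value of the Gram
determinant of $\int_{E_N}\cdot\,e^{\Omega_a}$ on this space is log-concave on
$(0,a_1]$. Let $N\to\infty$ and recall that $a_1$ is arbitrary. By Step 3 and
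Lemma \ref{basic}(ii), the function
\[
\Delta(a)=\prod_{j\geq0}\delta^{p-j,q-j}(I_a)^{\dim S'^{j,j}}
\]
satisfies $\Delta((1-s)a'+sa'')\ge\Delta(a')^{1-s}\Delta(a'')^s$ for all
$a',a''>0$ and $0<s<1$. Now $\Delta$ is the modulus of an analytic function
which, by Step 2, is not identically zero. So every $a>0$ lies between two
points at which $\Delta\ne0$, and hence $\Delta(a)\neq0$. The factor with $j=0$
is $\delta^{p,q}(I_a)$.
\end{pf}

Lemma \ref{curv} can now be applied to Witten's integral itself.

\begin{cor}\label{concave}
Each $\log\delta^{p,q}(I_a)$ is a concave function of the equivariant K\"ahler
class $a\varpi$. In particular, if $K=T$ and $\mu$ is replaced by $\mu-u$, then
$\log\delta_k(I_a)$ is concave in $u\in\liet$.
\end{cor}

\begin{rem}\label{sympl}
For a torus, $I_a(1)$ is, as a function of $u$, a multiple of the convolution
of the Duistermaat--Heckman measure with a Gaussian of variance $a^{-2}$.
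Letting $a\to\infty$ recovers the log-concavity of this measure \cite{Gr}.
Karshon's example \cite{Ka} of a measure which is not log-concave shows that
Theorem \ref{HR} fails for symplectic manifolds, already on classes of degree
at most two.
\end{rem}

\section{Asymptotics when $K$ is abelian}

Call a basis of a finite dimensional subspace $V\subseteq H^*_K(X)$
\emph{adapted} if every $V\cap\calk_r$ is spanned by a part of it. Let $M(V)$
be the sum of the levels of the vectors in an adapted basis. By Proposition
\ref{back}(ii),
\[
M(F_k)=\sum_\beta\|\beta\|^2\sum_{j\ge0}\dim H_K^{k-2j-d_\beta}(S_\beta).
\]
Expanding the Gram determinant in an adapted basis and using Lemma \ref{decay}
gives, for any $K$ and any $V$,
\begin{equation}\label{upper}
\limsup_{a\to\infty}\frac2{a^2}\log|\det(I_a|V)|\le-M(V).
\end{equation}
We shall show that there is no exponential cancellation when $V=F_k$.

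In this section $K=T$. For $x\in X$ let $\liet_x$ be the Lie algebra of its
stabiliser. Only finitely many affine subspaces of $\liet$ have the form
$\mu(x)+\liet_x^\perp$. Call $u\in\liet$ \emph{generic} if its distances from
these subspaces are all different. Generic points are dense, because the
squared distances are distinct polynomials in $u$.

\begin{prop}\label{generic}
If $0$ is generic, then $2a^{-2}\log\delta_k(I_a)\to-M(F_k)$ as $a\to\infty$.
\end{prop}

\begin{pf}
\emph{Step 1: the critical sets.} A point $x$ is critical for $\|\mu\|^2$ when
$\beta=\mu(x)$ lies in $\liet_x$. In that case $\beta$ is the point of
$\mu(x)+\liet_x^\perp$ nearest to $0$. By genericity, different $\beta$ have
different norms.

Let $Z$ be the component through $x$ of the fixed set of $\beta$, and put
$C=Z\cap\mu^{-1}(\beta)$. Let $T_Z$ be the largest subtorus acting trivially on
$Z$, with Lie algebra $\liez$. For $x'\in C$ the subspaces $\beta+\liez^\perp$
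and $\beta+\liet_{x'}^\perp$ both have nearest point $\beta$, so
$\liet_{x'}=\liez$ by genericity. Thus $0$ is a regular value of the moment map
$\mu-\beta:Z\to\liez^\perp$ of $T/T_Z$, and $Y=C/T$ is a compact K\"ahler
orbifold. Let $S_Z$ be the algebra of polynomials on $\liez$, pulled back to
$\liet$ by orthogonal projection. Then
\[
H^*_T(Z)=H^*_{T/T_Z}(Z)\otimes S_Z,\qquad H^*_T(C)=H^*(Y)\otimes S_Z.
\]
Write the normal bundle of $Z$ as $N^+\oplus N^-$, according to the Hessian of
$\la\mu,\beta\ra$. The stratum through $C$ has the equivariant cohomology of
$C$, and its codimension is the real rank of $N^-$ \cite{K2}.

\smallskip
\emph{Step 2: an adapted basis.} Let $y$ run through real homogeneous classes
in $H^*_{T/T_Z}(Z)$ which restrict to a basis of $H^*(Y)$, and let $f$ run
through the monomials of $S_Z$. Let $\alpha(y,f)$ be a real class given by
Proposition \ref{back}(iii) for $\eta=yf$, and extend linearly in $f$. It
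vanishes on $X_{\|\beta\|^2}$, since $\la\mu,\beta\ra<\|\beta\|^2$ there.

Consider these classes for all pairs $(\beta,Z)$. Restriction to the sets $C$
shows that the level of a nontrivial linear combination is the least
$\|\beta\|^2$ which occurs in it. So the classes are independent, and by
Proposition \ref{back}(ii) they form a basis of $H^*_T(X)$. Those which lie in
$F_k$ form an adapted basis of $F_k$. The Gram matrix is divided into blocks
indexed by the pairs $(\beta,Z)$.

\smallskip
\emph{Step 3: localisation.} Fix $(\beta,Z)$ and a class $\alpha=\alpha(y,f)$
attached to it, and let $\alpha'$ be any class. Put
$J(t)=\int_X(\alpha\alpha')(t)e^{a\omega+a\la\mu,t\ra}$. Moving the contour of
the Gaussian integral gives
\[
I_a(\alpha\alpha')=e^{a^2\|\beta\|^2/2}\,
\EE\big[e^{-ia\la\beta,\xi\ra}J(i\xi-a\beta)\big].
\]
Let $Z'$ be any component of the fixed set of $\beta$. Represent the
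equivariant Euler class $e_{Z'}$ of its normal bundle by means of an invariant
unitary connection. At $t=i\xi-a\beta$ the part of $e_{Z'}(t)$ of form degree
zero is a product of factors with real parts $-aw$, where $w$ runs through the
nonzero weights of $\beta$. So $e_{Z'}(t)$ is invertible, and its inverse grows
at most polynomially in $\xi$, uniformly for $a\geq1$. The localisation formula
\cite{AB,BV} gives
\[
J(t)=\sum_{Z'}\int_{Z'}
\frac{(\alpha\alpha')(t)\,e^{a\omega+a\la\mu,t\ra}}{e_{Z'}(t)}.
\]
(For generic $\xi$ both sides equal the same sum over the components of $X^T$,
and both sides are continuous in $\xi$.)

The class $\alpha$ vanishes on each $Z'\ne Z$ on which
$\la\mu,\beta\ra\le\|\beta\|^2$. The components on which
$\la\mu,\beta\ra>\|\beta\|^2$ contribute an exponentially small amount to
$e^{a^2\|\beta\|^2/2}I_a(\alpha\alpha')$. Up to an exponentially small error,
therefore,
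\begin{equation}\label{Zterm}
e^{a^2\|\beta\|^2/2}I_a(\alpha\alpha')=
\EE\int_Z\frac{\alpha\alpha'}{e_Z}(i\xi-a\beta)\;
e^{a\omega+ia\la\mu-\beta,\xi\ra}.
\end{equation}
The right hand side is zero if $\alpha'$ is attached to the same $\beta$ and to
a different component.

\smallskip
\emph{Step 4: the diagonal blocks.} On polynomials of bounded degree the
substitution $f(t)\mapsto f(t+a\beta)$ is unipotent, with entries polynomial in
$a$. So we may compute the block of $(\beta,Z)$ using the classes
$\alpha(y,f(\cdot+a\beta))$. For two such classes the first factor of the
integrand in (\ref{Zterm}) is
\[
(yy'ff')(i\xi)\cdot\frac{e(N^-)}{e(N^+)}(i\xi-a\beta).
\]
Expanding in $1/a$, we have for any $L$
\[
\frac{e(N^-)}{e(N^+)}(i\xi-a\beta)
=\kappa'a^b\Big(1+\sum_{j=1}^{L-1}a^{-j}\gamma_j(i\xi)+R_L\Big).
\]
Here $\kappa'\ne0$ and $b$ are constants, the $\gamma_j$ are closed polynomial
equivariant forms on $Z$, and $R_L$ is bounded by $a^{-L}$ times a polynomial
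in $\|\xi\|$. The contribution of $R_L$ to (\ref{Zterm}) is $O(a^{L_0-L})$ with
$L_0$ independent of $L$, so it is negligible if $L$ is large.

The other terms are Witten integrals on $Z$. Each is a sum of products of a
Gaussian trace on $S_Z$ and an integral for $T/T_Z$, to which Proposition
\ref{regular} applies. Multiply each basis vector by $a^{\deg y/2}$. Then the
terms with $j\ge1$ are of lower order, and the matrix (\ref{Zterm}), divided by
$a^{b+\dim_\CC Y}$, tends to a nonzero multiple of
\[
\Big(\int_Yyy'e^\omega\cdot g(ff')\Big).
\]
This is the Gram matrix of one of the spaces $F_{k'}$ of $H^*(Y)\otimes S_Z$,
and it is invertible by Lemma \ref{basic}.

Finally, multiply each basis vector attached to $\beta$ by
$e^{a^2\|\beta\|^2/4}$. We have just seen that the diagonal blocks and their
inverses then grow at most polynomially. The remaining blocks are exponentially
small, by Lemma \ref{decay} when the two $\beta$ differ and by Step 3 when they
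agree. The proposition follows.
\end{pf}

\section{Recovering the Morse stratification}

We now return to an arbitrary $K$ and an arbitrary moment map.

\begin{prop}\label{det}
For every $k$ we have $2a^{-2}\log\delta_k(I_a)\to-M(F_k)$ as $a\to\infty$.
\end{prop}

\begin{pf}
Suppose first that $K=T$. Let $M(u)$ be the value of $M(F_k)$ for the moment
map $\mu-u$. The ball of radius $s$ about $u$ lies in the ball of radius
$s+\|u-u'\|$ about $u'$. So the square roots of the levels of an adapted basis,
taken in increasing order, are Lipschitz functions of $u$, and $M$ is
continuous. Write $0=\sum s_ju_j$ as a convex combination of generic points
$u_j$. By Corollary \ref{concave} and Proposition \ref{generic},
\[
\liminf_{a\to\infty}2a^{-2}\log\delta_k(I_a)\ge-\sum s_jM(u_j).
\]
The $u_j$ can be taken arbitrarily near $0$. Together with (\ref{upper}) this
proves the claim for $T$.

In general, decompose the space $F_{k+2\nu}$ of $H^*_T(X)$ as
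$\cald F_k\oplus V$, where $V$ is the sum of the isotypic components for $W$
other than the anti-invariant one. This decomposition is orthogonal for
$I^T_a$. It is compatible with the filtration by $c_T$, which is $W$-stable.
Both summands satisfy (\ref{upper}), and for their sum the limit exists and
equality holds. Hence the same is true for each summand. Now apply (\ref{weyl})
and Lemma \ref{level}.
\end{pf}

Let $\|\cdot\|_a$ be the Hodge norm of the polarisation $I_a$.

\begin{thm}\label{morse}
i) Let $0\neq\alpha\in F_k$ and let $\{e_j\}$ be any basis of $F_k$. Then
\[
c(\alpha)=-\lim_{a\to\infty}\frac2{a^2}\log\max_j|I_a(\alpha\bar e_j)| .
\]
Each $\calk_r$ is a bigraded subspace of $H^*_K(X)$.

\noindent ii) For every nonzero $\alpha\in H^*_K(X)$,
\[
c(\alpha)=-\lim_{a\to\infty}\frac2{a^2}\log\|\alpha\|_a^2 .
\]

\noindent iii) Choose a bihomogeneous adapted basis, and let $H_r$ be the span
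of its vectors of level $r$, so that
$H_r\cong\bigoplus_{\|\beta\|^2=r}H_K^{*-d_\beta}(S_\beta)$. For each $(p,q)$
and all large $a$, the form $I_a(\alpha\bar\alpha')$ is nondegenerate on
$H_r\cap F^{p,q}$, and the identity (\ref{sign}) holds for $H_r$.
\end{thm}

\begin{pf}
Let $\{e_j\}$ be an adapted basis of $F_k$ with levels $c_j$, and put
\[
B_{jl}=e^{a^2(c_j+c_l)/4}I_a(e_j\bar e_l).
\]
Let $B^0$ be the block diagonal matrix which keeps only the entries with
$c_j=c_l$. By Lemma \ref{decay}, $B$ is subexponential and $B-B^0$ is
exponentially small. By Proposition \ref{det}, $1/\det B$ is subexponential.
Hence $B^{-1}$ is subexponential, and therefore so is $(B^0)^{-1}$.

i) The limit does not depend on the basis, so we use the adapted one. Let
$\alpha=\sum\alpha_je_j$ have level $c$. If $c_l=c$ then
\[
e^{a^2c/2}I_a(\alpha\bar e_l)=\sum_{c_j=c}\alpha_jB^0_{jl}
+\mbox{(an exponentially small term)}.
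\]
Since $(B^0)^{-1}$ is subexponential, the largest of these numbers has modulus
at least $e^{-o(a^2)}$. Lemma \ref{decay} gives the opposite bound, and the
formula follows. The circle acting by $z^{p-q}$ in bidegree $(p,q)$ preserves
$F_k$ and the pairing, so by the formula it preserves levels. As $\calk_r$ is
graded by degree, it is bigraded.

ii) We can now take the $e_j$ to be bihomogeneous. In the rescaled basis
$e^{a^2c_j/4}e_j$, the Gram matrix of each $F^{p,q}$ is a diagonal block of the
matrix $B$ for $F_{p+q}$. So it is subexponential and has a subexponential
inverse. It follows that the orthogonal projections onto the spaces $G^{p,q}$
have subexponential matrices, and hence so does the Hodge norm. The determinant
of the Hodge norm on $F_k$ is $|\det B|$, so its inverse matrix is
subexponential as well. Therefore
\[
\|\alpha\|_a^2=e^{o(a^2)}\sum_j|\alpha_j|^2e^{-a^2c_j/2}.
\]
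This proves (ii) for $\alpha\in F_k$. The general case follows because even and
odd classes are orthogonal.

iii) For large $a$, every matrix on the segment from $B$ to $B^0$ is invertible
on $F^{p,q}$ and on $F^{p-1,q-1}$. So the signatures of $h$ on these spaces are
the sums of its signatures on their intersections with the $H_r$. In passing
from $H_r\cap F^{p-1,q-1}$ to $H_r\cap F^{p,q}$, the signature changes by at
most $\dim H_r^{p,q}$ in absolute value. By Theorem \ref{HR} these changes add
up to $(-1)^q\sum_r\dim H_r^{p,q}$. So each of them equals
$(-1)^q\dim H_r^{p,q}$.
\end{pf}

\begin{rem}
Proposition \ref{det} says that the exponential decay rates of the Gram
determinants are the Morse series of $\|\mu\|^2$, weighted by the critical
values. For a torus, Corollary \ref{concave} then shows that each $M(F_k)$ is a
convex function of the constant added to $\mu$.
\end{rem}

\section{Singular quotients and reduction to a maximal torus}

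By Theorem \ref{morse}(i) the ring $H^*_K(X^{ss})=H^*_K(X)/\ker\rho$ is
bigraded. We make no assumption about stable points.

\begin{thm}\label{sing}
The class $\varpi$ is nilpotent in $H^*_K(X^{ss})$. There is a unique trace
$\ell$ on $H^*_K(X^{ss})$ such that
\[
I_a(\alpha)-\ell\big(\rho(\alpha)e^{a\varpi}\big)
\]
is exponentially small for every $\alpha\in H^*_K(X)$. For each $(p,q)$ and all
sufficiently large $a$, the form $\ell(\alpha\bar\alpha'e^{a\varpi})$ is
nondegenerate on the subspace $F^{p,q}$ of $H^*_K(X^{ss})$, and with $k=p+q$
\[
i^{p-q}(-1)^{k(k-1)/2}\,\ell(\alpha\bar\alpha\,e^{a\varpi})>0
\]
for every nonzero $\alpha\in F^{p,q}$ which is orthogonal to $F^{p-1,q-1}$.
\end{thm}

\begin{pf}
The class $\varpi$ restricts to zero on each orbit in $\mu^{-1}(0)$, and so on
a tubular neighbourhood of that orbit. Finitely many of these neighbourhoods,
say $m$, cover $\mu^{-1}(0)$, and their union contains $X_r$ for some $r>0$.
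Hence $c(\varpi^m)>0$, which proves nilpotence.

The $m$th derivative of $I_a(\alpha)$ is $I_a(\varpi^m\alpha)$, which is
exponentially small by Lemma \ref{decay}. Integrating $m$ times, we find a
unique polynomial $P_\alpha(a)$ which differs from $I_a(\alpha)$ by an
exponentially small function. (That the main term is a polynomial is known; see
\cite{P,JKKW}.) We have $P_\alpha'=P_{\varpi\alpha}$, and $P_\alpha=0$ if
$\alpha\in\ker\rho$. Put $\ell(\rho(\alpha))=P_\alpha(0)$. Then
$P_\alpha(a)=\ell(\rho(\alpha)e^{a\varpi})$ by Taylor's formula.

The map $\rho$ identifies the space $H_0$ of Theorem \ref{morse}(iii) with
$H^*_K(X^{ss})$. On $H_0\cap F^{p,q}$ the Gram matrix of $I_a$ has a
subexponential inverse, and it differs from the Gram matrix of
$\ell(\cdot\,e^{a\varpi})$ by an exponentially small matrix. So for large $a$
the latter is invertible and has the same signature. Now apply Theorem
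\ref{morse}(iii).
\end{pf}

Let $\rho_T:H^*_T(X)\to H^*_T(X^{ss,T})$ be the restriction to the semistable
set for $T$. In the next result, (i)$\Leftrightarrow$(ii) is contained in
\cite{R}, Lemma 7.10. Conditions (iii) and (iv) extend Lemma 7.10(iii) and
Lemma 7.5 of \cite{R}, and the theorem of Martin \cite{M}, to quotients with
strictly semistable points.

\begin{cor}\label{kernel}
For $\alpha\in H^k_K(X)$ the following are equivalent:

(i) $\alpha\in\ker\rho$;

(ii) $\cald\alpha\in\ker\rho_T$;

(iii) $\cald^2\alpha\in\ker\rho_T$;

(iv) $I_a(\alpha\alpha')\to0$ as $a\to\infty$, for every $\alpha'$ of degree at
most $k$.

\noindent In particular
$H^*_K(X^{ss})\cong H^*_T(X^{ss,T})^W/\,{\rm ann}(\cald^2)$.
\end{cor}

\begin{pf}
Lemma \ref{level} gives (i)$\Leftrightarrow$(ii), and (ii)$\Rightarrow$(iii) is
clear. Formula (\ref{weyl}) and Lemma \ref{decay} give (iii)$\Rightarrow$(iv).
If (iv) holds then the polynomials $P_{\alpha\alpha'}$ vanish, so
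$\rho(\alpha)=0$ by the nondegeneracy in Theorem \ref{sing}. The last statement
follows from (i)$\Leftrightarrow$(iii), since $H^*_K(X)$ maps onto both
$H^*_K(X^{ss})$ and $H^*_T(X^{ss,T})^W$.
\end{pf}

By (\ref{weyl}) and abelian localisation, condition (iv) is a finite set of
linear equations in the restrictions of $\alpha$ to $X^T$. So it determines all
relations in $H^*_K(X^{ss})$. Duality also restricts the structure of this ring.

\begin{cor}
The classes in $H^*_K(X^{ss})$ which are annihilated by every class of positive
degree form a space of dimension at most one.
\end{cor}

\begin{pf}
Otherwise there is a nonzero class $\alpha$ in this space with
$\ell(\alpha)=0$. Since $X^{ss}$ is connected,
$\ell(\alpha\bar\alpha'e^{a\varpi})=0$ for all $\alpha'$ and all $a$. This
contradicts Theorem \ref{sing}.
\end{pf}

\begin{example}
Let $K=S^1$, with an orthonormal coordinate $t$ on $\liek$. For a component $F$
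of the fixed set put $r_F(t)=\int_F\alpha e^{a\omega}/e_F$. Write
$I_a(\alpha)$ as an integral along the line ${\rm Re}\,t=1$, and move the
contour for each $F$ with $\mu(F)\ne0$ to the line ${\rm Re}\,t=-a\mu(F)$. This
gives
\begin{align*}
\ell(\rho(\alpha)e^{a\varpi})={}&\sqrt{2\pi}\;{\rm Res}_{t=0}\;
e^{t^2/2}\sum_{\mu(F)>0}e^{a\mu(F)t}r_F(t)\\
&+\frac1{i\sqrt{2\pi}}\int_{1-i\infty}^{1+i\infty}
e^{t^2/2}\sum_{\mu(F)=0}r_F(t)\,dt .
\end{align*}
The first term is the Jeffrey--Kirwan residue. The second is present only when
there are strictly semistable points.

For $K=SU(2)$ one inserts the factor $-\kappa_K\cald^2$. When $X=(\PP^1)^j$
with $j$ even, the second term comes from the configurations in which half of
the points lie at $0$ and half at $\infty$. For $j=2$ the quotient is a point,
$H^*_K(X^{ss})=\CC[t]$, and $\ell$ is a positive multiple of the Gaussian
trace. The spaces $G^{q,q}$ are then spanned by the polynomials $f_q$ in the
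proof of Lemma \ref{basic}.
\end{example}

\begin{example}
Let $X$ be an irreducible projective $G$-variety, with ample linearisation $L$,
which is nonsingular only along $X^{ss}$. Take an equivariant resolution which
is an isomorphism over $X^{ss}$, and an effective exceptional divisor $E$ with
$-E$ relatively ample. For large $j$ the semistable set of $L^j(-E)$ is
contained in $X^{ss}$, by \cite{Re}. It is equal to $X^{ss}$, because the
invariant sections of powers of $L$ vanish on the support of $E$. So the
conclusions of Theorem \ref{sing} hold for $H^*_G(X^{ss})$.

The Quot scheme construction of moduli of semistable bundles on a curve has
this form. Thus, whether or not the rank and degree are coprime, the cohomology
of the stack of semistable bundles, taken modulo scalar automorphisms, has a
trace for which duality and the Hodge--Riemann relations hold.
\end{example}

\end{document}
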